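\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mean}[1]{\langle #1\rangle}

\title[Infinite sumsets in primes and almost primes]{Infinite sumsets in the primes and in shifted almost primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is an infinite set $B$ of shifted primes $p-1$ such that $b+b'+1$ has at most two prime factors for all distinct $b,b'\in B$. We also construct increasing sequences for which $b_i+c_j$ is prime when $i\le j$ and has at most two prime factors when $i>j$. Under the generalized Elliott--Halberstam conjecture, we prove that the primes contain the sum of two infinite sets. The proofs rest on a law of large numbers for the Maynard--Tao sieve and on a correspondence principle.
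\end{abstract}

\maketitle

\section{Statement of Results}
\subsection{Introduction}
An \emph{IP set} consists of all finite sums of distinct terms of an infinite increasing sequence in $\N$. Every IP set is a set of multiple recurrence \cite{FK}. Writing $\PP$ for the set of primes, the shifted primes $\PP-1$ and $\PP+1$ are recurrent in much the same way. S\'ark\"ozy \cite{Sa} proved this for single recurrence. Linear and polynomial patterns were treated in \cite{FHK1,WZ,BLZ,FHK2}, and Sun \cite{Sun} treated the patterns $\{m,m+[n\alpha],\dots,m+k[n\alpha]\}$. Bergelson, Leibman and Ziegler \cite{BLZ} explained the resemblance: by the work of Green, Tao and Ziegler, $\PP\pm1$ contain the finite sums of arbitrarily long \emph{finite} sequences.

The infinite version of this explanation is open. It is not known whether $\PP\pm1$ contain an IP set, or even whether $\PP$ contains a sumset $B+C$ with $B$ and $C$ infinite. The second question is the prime analogue of the Erd\H{o}s sumset conjecture, which Moreira, Richter and Robertson \cite{MRR} proved for sets of positive density; see also \cite{KMRR}.

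In this paper we answer it unconditionally for numbers with at most two prime factors, and for the primes under a standard hypothesis on arithmetic progressions. Let $\PP_2$ be the set of primes and products of two primes.

\begin{thm}\label{clique}
Let $a\in\N$, $v\in\Z\setminus\{0\}$ and $\sigma\in\{1,-1\}$. There is an increasing sequence $(b_j)$ in $\N$ such that
\[
ab_j+\sigma\in\PP\quad\text{for all }j,\qquad b_j+vb_i+\sigma\in\PP_2\quad\text{for all }i<j.
\]
\end{thm}

Taking $v=1$ and $a=1$ or $2$, and using Ramsey's theorem for the last part, we obtain the following.

\begin{cor}\label{cor}
\begin{enumerate}
\item There is an infinite set $B\subset\PP-1$ with $b+b'\in\PP_2-1$ for all distinct $b,b'\in B$. The same holds with $+1$ in place of $-1$.
\item There is an infinite set of primes, any two elements $p,q$ of which satisfy $(p+q)/2\in\PP_2$.
\item At least one of $\PP$ and $\PP_2\setminus\PP$ contains the sum of two infinite sets.
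\end{enumerate}
\end{cor}

In a sumset, half of the sums can be made prime.

\begin{thm}\label{mixed}
There are increasing sequences $(b_i)$ and $(c_j)$ in $\N$ such that $b_i+c_j\in\PP$ for $i\le j$ and $b_i+c_j\in\PP_2$ for $i>j$.
\end{thm}

All of them can be made prime under the generalized Elliott--Halberstam conjecture (GEH), which is recalled in Section 2.

\begin{thm}\label{geh}
Assume GEH. Then there are infinite sets $B,C\subset\N$ with $B+C\subset\PP$.
\end{thm}

Balog \cite{Ba} found arbitrarily large finite sets of primes with prime pairwise averages. Granville \cite{Gr} obtained infinite such sets, and hence infinite sumsets in $\PP$, from the prime tuples conjecture. That conjecture contains the twin prime conjecture, which is not known to follow from GEH.

The closest unconditional result is due to Tao and Ziegler \cite{TZ}. They found increasing sequences with $b_i+c_j$ prime for $i<j$, with no information about the other sums. Theorem \ref{mixed} strengthens this. McGrath \cite{McG} had earlier proved a one-sided result of the same kind for sums of two squares. We are not aware of an earlier unconditional proof, for any fixed $r$, that the numbers with at most $r$ prime factors contain the sum of two infinite sets.

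\begin{rem}
We do not know how to remove GEH from Theorem \ref{geh}, and our method does not reach sums of three terms. In particular the question about IP sets remains open.
\end{rem}

\subsection{Strategy and Organization}
We use the Maynard--Tao sieve \cite{May} with the linear forms divided into bins, as in \cite{BFM,McG,TZ}. For a random $y$, it produces a prime in each large bin with probability bounded below. That is not enough to continue a construction in which the next bin depends on earlier choices.

We show that sieve weights, summed over a large bin, obey a law of large numbers. Upper and lower bound sieves then apply to almost every individual $y$. To detect $\PP_2$ we need weights of level slightly above $N^{1/2}$, and their variance is estimated with Kloosterman fractions. Matom\"aki \cite{Mat} used the variance of a weighted sieve in this way to find $\PP_2$ in almost all very short intervals.

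We then choose each bin as a sample from the sieve measure attached to the earlier bins. In the limit the relation ``$b+y+1$ is prime'' is described by a kernel of integral $1$ on a probability space. Under GEH the kernel is at most $2$, so its support either overlaps its transpose or is a tournament. Both alternatives give an infinite sumset.

Section 2 collects the results we quote. Section 3 contains the sieve estimates, and Section 4 proves the three theorems. Section 5 gives two further applications.

\section{Background}
\subsection{Notation}
We write $P^-(n)$ for the least prime factor of $n$, with $P^-(1)=\infty$. We write $\omega(n)$ for the number of distinct prime factors, $\tau$ for the divisor function and $\phi$ for the Euler function. Put $e(t)=e^{2\pi it}$ and $V(z)=\prod_{p\le z}(1-1/p)\asymp1/\log z$. The symbol $o(1)$ refers to $N\to\infty$ with all other data fixed. A quantity is \emph{negligible} if it is $O_A((\log N)^{-A})$ for every $A$.

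\subsection{Sieve weights}
The first lemma is the fundamental lemma of sieve theory \cite[Theorem 19.1]{Kou}.

\begin{lem}\label{fund}
Let $k\ge1$, $s\ge2$, let $z$ be large, and let $\mathcal P$ be a set of primes $\le z$. There are $\lambda_d^\pm\in[-1,1]$, supported on squarefree $d\le z^s$ composed of primes in $\mathcal P$, with the following properties. The functions $\beta^\pm(n)=\sum_{d\mid n}\lambda^\pm_d$ bound from above and below the indicator of the integers with no prime factor in $\mathcal P$. For every multiplicative $g$ with $0\le g(p)\le k/\max(p,k+1)$,
\[
\sum_d\lambda_d^\pm g(d)=\bigl(1+O_k(s^{-s/2})\bigr)\prod_{p\in\mathcal P}(1-g(p)).
\]
\end{lem}

The second is Selberg's upper bound sieve \cite[Chapter 3]{HR}.

\begin{lem}\label{selberg}
Let $R\ge z\ge2$. There are $\rho_d\in[-1,1]$, supported on squarefree $d\le R$ with $P^-(d)>z$, such that $\rho_1=1$ and $\sum_{d,d'}\rho_d\rho_{d'}/[d,d']\le(V(z)\log R)^{-1}$.
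\end{lem}

The third is Greaves' weighted sieve for two prime factors, which is valid for degree below $2-\delta_2$ with $\delta_2=0.04456\ldots$; see \cite{Gre1} and \cite[Chapter 5]{Gre2}.

\begin{thm}[Greaves]\label{greaves}
There are $c,C>0$ such that for all large $D$ there are real $\lambda_d$, supported on squarefree $d\le D$, with $|\lambda_d|\le\tau(d)^C$, $\sum_d\lambda_d/d\ge c/\log D$, and
\[
\sum_{d\mid n}\lambda_d\le C\,\frac{\log P^-(n)}{\log D}\,\one_{\omega(n)\le2}\qquad(1<n\le D^{1.954}).
\]
\end{thm}

This result is usually phrased as a lower bound, with the standard remainder term, for a weighted count of almost primes in a nonnegative sequence. The weight of $n$ is majorized by the right side above. Our pointwise formulation follows from that one by linear programming duality.

\subsection{Kloosterman fractions}
A bar denotes an inverse modulo the denominator.

\begin{thm}[Bettin and Chandee {\cite[Theorem 1]{BC}}]\label{bc}
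Let $\Delta\ne0$ be a fixed integer. Let $\xi,\xi',\xi''$ be sequences supported on $[M/2,M]$, $[M'/2,M']$ and $[A/2,A]$, where $A\le MM'$. For every $\varepsilon>0$,
\begin{multline*}
\sum_{j}\sum_{(m,m')=1}\xi_m\xi'_{m'}\xi''_j\,e\Bigl(\frac{\Delta j\overline m}{m'}\Bigr)\ll\|\xi\|_2\|\xi'\|_2\|\xi''\|_2\,(AMM')^{\varepsilon}\\
\times\Bigl((AMM')^{7/20}(M+M')^{1/4}+(AMM')^{3/8}(AM+AM')^{1/8}\Bigr).
\end{multline*}
\end{thm}

\subsection{The generalized Elliott--Halberstam conjecture}
We need only the following special case of GEH \cite[Claim 2.6]{Pol}. Fix $\vartheta<1$ and $\varepsilon,A>0$. Let $M,M'\ge x^\varepsilon$ with $MM'\asymp x$. Let $\xi$ be supported on $[M,2M]$ with $|\xi(n)|\le(\tau(n)\log x)^{O(1)}$, and let $I\subset[M',2M']$ be an interval. Then
\[
\sum_{q\le x^\vartheta}\max_{(r,q)=1}\Bigl|\sum_{n\equiv r\,(q)}(\xi*\one_I)(n)-\frac1{\phi(q)}\sum_{(n,q)=1}(\xi*\one_I)(n)\Bigr|\ll\frac{x}{(\log x)^A}.
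\]

\section{Estimation of Sieve Weights on Large Bins}
Fix $a\in\N$, $\sigma=\pm1$ and a sequence $K_0=1,K_1,K_2,\dots$ of positive integers. An \emph{admissible family} consists of the following data.
\begin{itemize}
\item Disjoint sets $\cL_0,\dots,\cL_m$ of linear forms, called \emph{bins}, with $|\cL_i|=K_i$. Here $\cL_0=\{ay+\sigma\}$, the other forms have the shape $y+h$ with $h\in\Z$, and no two forms are proportional.
\item A class $c\bmod W$ such that $L(c)$ is coprime to $W$ for every form $L$. The modulus $W$ is squarefree and is divisible by all primes that divide $a$ or are at most $k=K_0+\dots+K_m$.
\end{itemize}
This section proves the following.

\begin{prop}\label{main}
Suppose that $K_i$ grows fast enough. There are numbers $u_i>0$ and, for every admissible family and all large $N$, a probability measure $\mu_N$ on $\{y\in[N,2N]:y\equiv c\ (W)\}$ with the following properties. Its point masses are $o(1)$, and $\mu_N(ay+\sigma\in\PP)\ge u_0/3$. For $F\subset\cL_i$ put
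\[
d_F=\frac{|F|}{K_i},\qquad Y_F(y)=\frac1{u_iK_i}\,\#\{L\in F:L(y)\in\PP\}.
\]
For every $\delta>0$ there is $i(\delta)$, independent of the family, such that for $i(\delta)\le i\le m$, all $F\subset\cL_i$ and all sufficiently large $N$:
\begin{enumerate}
\item $\bigl|\int Y_F\,d\mu_N-d_F\bigr|\le\delta$;
\item if $d_F\ge\delta$, then $\mu_N\bigl(L(y)\notin\PP_2\text{ for all }L\in F\bigr)\le\delta$;
\item $\int(Y_F-4d_F)_+^2\,d\mu_N\le\delta$;
\item under GEH, $\mu_N(Y_F>2d_F+\delta)\le\delta$.
\end{enumerate}
\end{prop}

\subsection{Independence of divisor sums}
Put $Q=\exp((\log N)^{1/3})$ and $U=V(Q)\log N$. Let $\cR$ be the set of squarefree $r$ with $P^-(r)>Q$. Fix a smooth $f\ge0$ supported on $[1,2]$ with $\int f=1$. Consider the integers $y\equiv c\ (W)$ for which no $L(y)$ has a prime factor $\le Q$. Let $\E$ denote the average over them with weight $f(y/N)$.

A \emph{divisor sum of level $D$} is an expression
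\[
\Phi(y)=\sum_{d_L\in\cR,\ \prod_Ld_L\le D}\lambda_{(d_L)}\prod_L\one_{d_L\mid L(y)},\qquad|\lambda_{(d_L)}|\le\Bigl(\log N\prod_L\tau(d_L)\Bigr)^{O(1)}.
\]
Its \emph{mean} is $\mean\Phi=\sum\lambda_{(d_L)}/\prod_Ld_L$. This is the expectation of $\Phi$ when the indicators $\one_{p\mid L(y)}$ are replaced by independent Bernoulli variables of mean $1/p$. Products of divisor sums are divisor sums, and their levels multiply. Means multiply when the factors involve disjoint sets of forms or of primes.

\begin{lem}\label{indep}
Let $\kappa=10^{-4}$ and $\vartheta=0.513$. Under GEH, $\kappa$ and $\vartheta$ may instead be any positive numbers with $\kappa+\vartheta<1$. Let $J$ be a set of at most two forms outside $\cL_0$. Let $\Phi$ be a divisor sum of level $N^\kappa$ not involving $J$. For $L\in J$ let $G_L$ be a divisor sum of level $N^\vartheta$ involving only $L$. Then, up to a negligible error,
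\begin{equation}\label{e1}
\E\Bigl[\Phi\prod_{L\in J}G_L\Bigr]=\mean\Phi\prod_{L\in J}\mean{G_L}.
\end{equation}
If $\kappa=10^{-4}$ and $L$ is any form not involved in $\Phi$, then, up to a negligible error,
\begin{equation}\label{e2}
\E\bigl[\Phi\,\one_{L(y)\in\PP}\bigr]=(1+o(1))\,\mean\Phi/U.
\end{equation}
\end{lem}

\begin{proof}
Let $\Pi$ be the product of all the forms, and let $\rho(p)$ be its number of roots modulo $p$. For $p\nmid W$ we have $1\le\rho(p)\le k<p$. Take $\beta^\pm$ from Lemma \ref{fund} for the primes $p\le Q$ not dividing $W$, with $s=(\log N)^{1/3}$. Their level is $N^{o(1)}$. So, with a negligible relative error, both sums $\sum_{y\equiv c}f(y/N)\beta^\pm(\Pi(y))$ equal
\[
Z=\frac NW\prod_{p\le Q,\ p\nmid W}\Bigl(1-\frac{\rho(p)}p\Bigr)\gg\frac N{(\log N)^k}.
\]
Both $\beta^+(\Pi(y))$ and the functions being averaged are bounded by powers of $\log N\prod_L\tau(L(y))$, whose moments are $(\log N)^{O(1)}$. By the Cauchy--Schwarz inequality, we may therefore replace $\E$ by the sum over $y\equiv c$ with weight $f(y/N)\beta^+(\Pi(y))/Z$.

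A prime $p>Q$ divides at most one of the values $L(y)$. So terms whose moduli $d_L$ are not pairwise coprime vanish. On the right sides of \eqref{e1} and \eqref{e2}, such terms contribute $\ll(\log N)^{O(1)}\sum_{p>Q}p^{-2}$, which is negligible. Expanding $\beta^+$ and $\Phi$ leaves $N^{\kappa+o(1)}$ residue classes to squarefree moduli $q\le N^{\kappa+o(1)}$. If $|J|\le1$, counting integers in residue classes gives \eqref{e1}, with total error $N^{\kappa+\vartheta+o(1)}$ before division by $Z$.

Now let $J=\{y+h,y+h'\}$, and put $n=y+h$ and $\Delta=h'-h$. Replacing $f((n-h)/N)$ by $f(n/N)$ costs $N^{o(1)}$ in each class.

\textbf{Case that $\kappa=10^{-4}$ and $\vartheta=0.513$.} Fix a class $n\equiv r\ (q)$ and put $D=N^{0.513}$. The moduli $d_1,d_2\le D$ in the two sums $G_L$ may be taken coprime to each other and to $q$. By Poisson summation,
\[
\sum_{\substack{n\equiv r\,(q)\\ d_1\mid n,\ d_2\mid n+\Delta}}f\Bigl(\frac nN\Bigr)=\frac N{qd_1d_2}\sum_{j\in\Z}\widehat f\Bigl(\frac{jN}{qd_1d_2}\Bigr)e\Bigl(\frac{jr\overline{d_1d_2}}q-\frac{j\Delta\overline{qd_1}}{d_2}\Bigr).
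\]
The term $j=0$ is the main term. In the rest, restrict to dyadic ranges $d_1\asymp D_1$, $d_2\asymp D_2$, $|j|\asymp A$, and put $H=D_1D_2$. By the decay of $\widehat f$ we may assume $A\le qHN^{\varepsilon-1}$. Fix the classes of $d_1$ and $d_2$ modulo $q$, so that $e(jr\overline{d_1d_2}/q)$ depends only on $j$. The identity
\[
\frac1{d_1d_2}\widehat f\Bigl(\frac{jN}{qd_1d_2}\Bigr)=\frac1H\int f\Bigl(\frac{td_1d_2}H\Bigr)e\Bigl(-\frac{jNt}{qH}\Bigr)dt
\]
and Mellin inversion for $f$ separate the variables at bounded cost. Theorem \ref{bc}, with $m=qd_1$ and $m'=d_2$, bounds the contribution of these ranges by
\begin{align*}
&N^{O(\varepsilon)}q^2\,\frac N{qH}\,(AH)^{1/2}\Bigl((AqH)^{7/20}(qD)^{1/4}+(AqH)^{3/8}(AqD)^{1/8}\Bigr)\\
&\qquad\ll N^{O(\varepsilon)}q^3\bigl(N^{3/20}H^{7/10}D^{1/4}+H^{7/8}D^{1/8}\bigr)\\
&\qquad\ll N^{O(\varepsilon)}q^3\bigl(N^{3/20}D^{33/20}+D^{15/8}\bigr)\ll q^3N^{0.9965}.
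\end{align*}
The total error over all ranges and classes is $N^{0.9965+4\kappa+o(1)}$, which proves \eqref{e1}.

\textbf{Case that GEH holds.} Expand $G_{y+h'}$ as well, and write $G=G_{y+h}$ as a function of $n$. We must sum $f(n/N)G(n)$ over classes $r\bmod q$, where $q\le N^{\vartheta_1}$ is squarefree and $\vartheta_1<1$ is fixed. Each modulus carries total weight at most $(\tau(q)\log N)^{O(1)}$. The number $g=(r,q)$ divides the modulus coming from $\beta^+$. Hence $g=N^{o(1)}$ and $G(gn')=G(n')$. It suffices to show, for each such $g$ and every $A$, that
\[
\sum_{q'\le N^{\vartheta_1}}\max_{(r',q')=1}\Bigl|\sum_{n'\equiv r'\,(q')}f\Bigl(\frac{gn'}N\Bigr)G(n')-\frac N{gq'}\mean G\Bigr|\ll_A\frac N{g(\log N)^A},
\]
since the divisor weights can then be inserted by the Cauchy--Schwarz inequality and the usual bound for divisor sums in progressions.

Write $G=\lambda*1$. The terms with $d\le N^{(1-\vartheta_1)/2}$ are counted directly. In the other terms, both $d$ and $n'/d$ exceed a fixed power of $N$. We split their ranges into intervals of ratio $1+(\log N)^{-B}$ to remove $f$, and apply GEH. Together the two parts have main term $\frac N{gq'}\sum_{(d,q')=1}\lambda_d/d$. Dropping the condition $(d,q')=1$ is negligible, because all prime factors of $d$ exceed $Q$. This proves \eqref{e1}.

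Finally, for \eqref{e2}, apply the Bombieri--Vinogradov theorem to the classes modulo $q$ on which $L$ is coprime to $q$. Such a class has main term $\phi(q)^{-1}\int f(t/N)\,dt/\log L(t)$, since every prime factor of $a$ divides $q$. We have $\phi(d)=d(1+O(Q^{-1}\log N))$ for $d\in\cR$ with $d\le N$. The sum over the moduli of $\beta^+$ is evaluated by Lemma \ref{fund} with density $(\rho(p)-1)/(p-1)$. The total main term is
\[
(1+o(1))\,\mean\Phi\,\frac N{\phi(W)\log N}\prod_{p\le Q,\ p\nmid W}\frac{p-\rho(p)}{p-1}=(1+o(1))\,\mean\Phi\,\frac ZU.\qedhere
\]
\end{proof}

\subsection{The sieve measure}
For $i\ge0$ put $\theta_i=2^{-i-3}10^{-4}$ and $\eta_i=e^{-i^2}/4$. For $0<\alpha<\theta_i/4$ let
\[
\ell=\int_\alpha^{\theta_i/4}\frac{dt}t,\qquad\gamma=\int_\alpha^{\theta_i/4}\frac{dt}{t^2}.
\]
The ratio $\ell/\gamma$ is at least $\alpha$, and it tends to $0$ and to $\theta_i/4$ at the two ends of the range of $\alpha$. So we can choose $\alpha=\alpha_i$ with $K_i\ell/\gamma=\eta_i\theta_i/2$. Put $u_i=\ell^2/\gamma$. Then $\alpha_i\le\theta_i/(8K_i)$, so $\ell\ge\log K_i$ and $u_iK_i\ge\frac12\eta_i\theta_i\log K_i$. The growth condition in Proposition \ref{main} is that this last quantity be at least $e^{i^2}$ for $i\ge1$. In particular
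\begin{equation}\label{gain}
u_iK_i\ge e^{i^2}\qquad(i\ge1).
\end{equation}

For $r\in\cR$ define
\[
\zeta_r(n)=\prod_{p\mid r}\frac{1-p\one_{p\mid n}}{p-1}.
\]
Then $\mean{\zeta_r\zeta_{r'}}=\one_{r=r'}/\phi(r)$, and $\zeta_r(n)=1/\phi(r)$ when $(n,r)=1$. Let $g_i(r)=\log N/\log r$ for $N^{\alpha_i}<r\le N^{\theta_i/4}$, and $g_i(r)=0$ otherwise. Define
\[
\Psi_i(y)=\sum_{\substack{r_L\in\cR\ (L\in\cL_i)\\ \prod_Lr_L\le N^{\theta_i}}}\ \prod_{L\in\cL_i}g_i(r_L)\,\zeta_{r_L}(L(y)).
\]
This is a divisor sum of level $N^{\theta_i}$. We let $\mu_N$ be the probability measure obtained from $\E$ by inserting the weight $\prod_{i\le m}\Psi_i^2$. This weight has level at most $N^{10^{-4}/2}$.

For $J\subset\cL_i$, let $\Psi_{i,J}$ be obtained from $\Psi_i$ by replacing $\zeta_{r_L}(L(y))$ with $1/\phi(r_L)$ for $L\in J$. It does not involve $J$. It equals $\Psi_i$ whenever $P^-(L(y))>N^{\theta_i/4}$ for all $L\in J$.

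\begin{lem}\label{maynard}
For large $N$ we have $\mean{\Psi_i^2}\asymp_iU^{K_i}$. If $|J|\le2$, then
\[
1-2\eta_i\le\frac{\mean{\Psi_{i,J}^2}}{(u_iU)^{|J|}\mean{\Psi_i^2}}\le1+2\eta_i.
\]
\end{lem}

\begin{proof}
We drop the index $i$. By Lemma \ref{fund}, the number of elements of $\cR$ up to $t$ is $(1+o(1))V(Q)t$ for $t\ge N^{\alpha/2}$. Partial summation gives
\[
S_1:=\sum_{r\in\cR}\frac{g(r)}{\phi(r)}=(1+o(1))U\ell,\qquad S_2:=\sum_{r\in\cR}\frac{g(r)^2}{\phi(r)}=(1+o(1))U\gamma.
\]
By orthogonality,
\[
\mean{\Psi_J^2}=\sum_{(r_L)_{L\notin J}}\ \prod_{L\notin J}\frac{g(r_L)^2}{\phi(r_L)}\Bigl(\sum_{(r_L)_{L\in J}}\one_{\prod_Lr_L\le N^\theta}\prod_{L\in J}\frac{g(r_L)}{\phi(r_L)}\Bigr)^2.
\]
The inner sum is at most $S_1^{|J|}$, with equality if $\prod_{L\notin J}r_L\le N^{\theta/2}$. Let the $r_L$ be independent with law $g(r)^2/(\phi(r)S_2)$. Then $\log r_L/\log N$ has expectation $S_1/S_2$. By Markov's inequality, the condition for equality fails with probability at most $2KS_1/(\theta S_2)=\eta+o(1)$. Hence $\mean{\Psi_J^2}$ lies between $1-\eta-o(1)$ and $1$ times $S_1^{2|J|}S_2^{K-|J|}$. Since $S_1^2/S_2=(1+o(1))uU$, the lemma follows.
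\end{proof}

\subsection{A law of large numbers}

\begin{lem}\label{lln}
Let $\kappa,\vartheta$ be as in Lemma \ref{indep}, and fix $\vartheta'<\vartheta$ and $C\ge1$. There is a sequence $\varepsilon_i\to0$, independent of the family, such that the following holds for all large $i$.

Put $z=N^{1/i}$. Let $\psi(n)=\sum_{d\mid n}\lambda_d$, where $|\lambda_d|\le\tau(d)^C$ and $\lambda$ is supported on squarefree $d\le N^{\vartheta'}$ with $P^-(d)>z$. Put $x=V(z)\mean\psi\log N$, and for $F\subset\cL_i$ put
\[
X_F(y)=\frac1{u_iK_i}\sum_{L\in F}\one_{P^-(L(y))>z}\,\psi(L(y)).
\]
Let $\Theta\ge0$ be a divisor sum not involving $\cL_i$, with $\mean\Theta\ge(\log N)^{-O(1)}$, such that $\Theta\Psi_i^2$ has level $N^\kappa$. Let $\nu$ be the probability measure obtained from $\E$ by inserting the weight $\Theta\Psi_i^2$. Then, for large $N$,
\[
\int(X_F-xd_F)^2\,d\nu\le\varepsilon_i.
\]
\end{lem}

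\begin{proof}
Call a quantity \emph{small} if, for large $N$, it is $O_B(B^{-i})$ for every $B$, uniformly in the family and in $\Theta$. Thus $\eta_i$, $1/K_i$ and $1/(u_iK_i)$ are small. An integer $n\le3N$ has at most $2i$ prime factors above $z$, so $|\psi(n)|\le M:=(1+2^C)^{2i}$. Also $|\mean\psi|\le i^{O(1)}$.

Let $\chi$ be the indicator of the integers with no prime factor in $(Q,z]$. Take $\beta^\pm$ from Lemma \ref{fund} for these primes, with $s=i/\sqrt{\log i}$. Then $s^{-s/2}$ is small, so
\[
\mean{\beta^\pm}=(1+\text{small})\,V(z)/V(Q).
\]
The level of $\beta^\pm$ is $N^{1/\sqrt{\log i}}$. So for large $i$ the function $\widetilde w=\beta^+\psi$ is a divisor sum of level $N^\vartheta$, with mean $\mean{\beta^+}\mean\psi$. Put $w=\chi\psi$. On integers up to $3N$,
\[
|w|,|\widetilde w|\le M\beta^+,\qquad|w-\widetilde w|\le M(\beta^+-\beta^-).
\]

Let $J=\{L,L'\}\subset\cL_i$, and use subscripts for evaluation at $L(y)$ and $L'(y)$. Since $z\ge N^{\theta_i/4}$, we have $\Psi_i^2w_Lw_{L'}=\Psi_{i,J}^2w_Lw_{L'}$. Moreover
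\[
|w_Lw_{L'}-\widetilde w_L\widetilde w_{L'}|\le M^2\bigl((\beta^+_L-\beta^-_L)\beta^+_{L'}+\beta^+_L(\beta^+_{L'}-\beta^-_{L'})\bigr).
\]
Apply \eqref{e1} with $\Phi=\Theta\Psi_{i,J}^2\ge0$ to $\widetilde w_L\widetilde w_{L'}$ and to this upper bound. Use Lemma \ref{maynard} and $UV(z)/V(Q)=V(z)\log N\asymp i$. We obtain
\[
\int w_Lw_{L'}\,d\nu=u_i^2(x^2+\text{small}).
\]
The same argument with one form, together with $w^2\le M^2\chi$, gives
\[
\int w_L\,d\nu=u_i(x+\text{small}),\qquad\int w_L^2\,d\nu\ll iM^2u_i.
\]
On the support of $\nu$ we have $X_F=(u_iK_i)^{-1}\sum_{L\in F}w_L$. Hence $\int X_F\,d\nu=xd_F+\text{small}$, and
\[
\int X_F^2\,d\nu=x^2d_F^2+\text{small}+O\Bigl(\frac{iM^2}{u_iK_i}\Bigr).
\]
The last term is small by \eqref{gain}. As $|x|\le i^{O(1)}$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
The weights are $N^{o(1)}$ and their total mass is $N^{1+o(1)}$, so point masses are $N^{-1+o(1)}$. By \eqref{e2} and Lemma \ref{maynard}, for $L\in\cL_i$ we have
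\[
\bigl|\mu_N(L(y)\in\PP)/u_i-1\bigr|\le2\eta_i+o(1).
\]
This gives the lower bound for $ay+\sigma$ and also (1). In the proofs of (2) and (3) we use Lemma \ref{lln} with $\Theta=\prod_{j\ne i}\Psi_j^2$, so that $\nu=\mu_N$.

\textbf{Proof of (2).} Take $\lambda$ from Theorem \ref{greaves} with $D=N^{0.512}$, and note that $3N\le D^{1.954}$ for large $N$. Let $\psi$ be the part of $\lambda*1$ coming from the $d$ with $P^-(d)>z$. We first show that $x\gg1$ for large $i$.

We have $\sum_{n\le N}(\lambda*1)(n)\gg N/\log N$. For $p\le z$, the number of $n\le N$ with $P^-(n)=p$ and $\omega(n)\le2$ is $O(N/(p\log N))$. So the terms with $P^-(n)\le z$ contribute at most
\[
O\Bigl(\frac N{(\log N)^2}\sum_{p\le z}\frac{\log p}p\Bigr)=O\Bigl(\frac N{i\log N}\Bigr).
\]
Hence $\sum_{n\le N,\,P^-(n)>z}\psi(n)\gg N/\log N$ for large $i$. By Lemma \ref{fund} with $s=0.4i$, applied to $n/d$, this sum equals $NV(z)(\mean\psi+O(i^{O(1)}s^{-s/2}))$. So $x\gg1$.

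By Lemma \ref{lln} and Chebyshev's inequality, $\mu_N(X_F\le0)\ll\varepsilon_i/\delta^2$. If $X_F(y)>0$, then some $L\in F$ has $P^-(L(y))>z$ and $\omega(L(y))\le2$. The probability that some $L(y)$ is divisible by the square of a prime above $z$ is at most $N^{-1/i+o(1)}$. This proves (2).

\textbf{Proof of (3).} Take $\psi(n)=(\sum_{d\mid n}\rho_d)^2$ from Lemma \ref{selberg}, with $R=N^{1/4}$. Then $Y_F\le X_F$ and $x\le\log N/\log R=4$. So $(Y_F-4d_F)_+\le|X_F-xd_F|$, and Lemma \ref{lln} applies.

\textbf{Proof of (4).} Fix $\kappa>0$ with $2/(1-3\kappa)\le2+\delta/2$ and $\kappa<1/10$. Take the same $\psi$ with $R=N^{(1-3\kappa)/2}$. Then $Y_F\le X_F$ and $x\le2+\delta/2$. It suffices to bound the $\mu_N$-measure of
\[
\mathcal E=\{y:|X_F(y)-xd_F|>\delta/2\}.
\]
Lemma \ref{lln} does not apply to $\mu_N$ directly, because the first bins use too much of the available level. We compare $\mu_N$ with a measure of lower level.

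Choose $j_0$ with $2\sum_{j>j_0}\theta_j\le\kappa/2$. Let $\cL^*=\bigcup_{j\le j_0}\cL_j$ and $k^*=|\cL^*|$. Let $\varepsilon>0$ be small in terms of $j_0$, $\kappa$ and $\delta$. Let $\mathcal G$ be the event that $P^-(L(y))>N^\varepsilon$ for all $L\in\cL^*$. We claim that
\begin{equation}\label{rough}
\mu_N(\mathcal G^c)\ll_{j_0}\varepsilon.
\end{equation}
Estimates of this kind go back to Pintz \cite{Pin}.

Let $L\in\cL_j$ with $j\le j_0$, and let $Q<p\le N^\varepsilon$. If $p\mid L(y)$ and $p\nmid r$, then $\zeta_{pr}(L(y))=-\zeta_r(L(y))$. Let $b(r)$ be the coefficient in $\Psi_j$ as a function of $r=r_L$, the other variables being fixed. By orthogonality,
\[
\mean{\Psi_j^2\one_{p\mid L(y)}}=\frac1p\sum_{(r_{L'})_{L'\ne L}}\ \prod_{L'\ne L}\frac1{\phi(r_{L'})}\sum_{r\in\cR,\ p\nmid r}\frac{(b(r)-b(pr))^2}{\phi(r)}.
\]
The function $b$ is a bounded multiple of $\log N/\log r$ on a subinterval of $(N^{\alpha_j},N^{\theta_j/4}]$, and vanishes elsewhere. So $b(r)-b(pr)\ll_j\log p/\log N$ outside two intervals $(t/p,t]$ with $t\ge N^{\alpha_j}$. On these intervals $\sum_{r\in\cR}1/\phi(r)\ll V(Q)\log p$. We also have
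\begin{equation}\label{total}
\sum_{r\in\cR,\ r\le N}\frac1{\phi(r)}\le\frac{V(Q)}{V(N)}\ll U.
\end{equation}
Therefore $\mean{\Psi_j^2\one_{p\mid L(y)}}\ll_jU^{K_j}\log p/(p\log N)$. Sum over $p$ and $L$, and apply \eqref{e1} and Lemma \ref{maynard}. This proves \eqref{rough}.

Now take $\beta^+$ from Lemma \ref{fund} for the primes in $(Q,N^\varepsilon]$, with $s=2$. Then $\mean{\beta^+}\asymp_\varepsilon1/U$. For $i>j_0$, let $\nu$ be the measure of Lemma \ref{lln} with
\[
\Theta=\prod_{L\in\cL^*}\beta^+(L(y))\prod_{j>j_0,\ j\ne i}\Psi_j^2.
\]
If $2\varepsilon k^*\le\kappa/2$, then $\Theta\Psi_i^2$ has level $N^\kappa$. Under GEH the lemma applies with $\vartheta=1-2\kappa$ and $\vartheta'=1-3\kappa$. It gives $\nu(\mathcal E)\le4\varepsilon_i/\delta^2$.

Since $|\zeta_r(n)|=1/\phi(r/(r,n))$, the bound \eqref{total} gives $\sum_{r\le N}|\zeta_r(n)|\ll\tau(n)U$. On $\mathcal G$ we have $\tau(L(y))\ll_\varepsilon1$ and $\beta^+(L(y))\ge1$ for $L\in\cL^*$. Hence, on $\mathcal G$,
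\[
\prod_{j\le j_0}\frac{\Psi_j^2}{\mean{\Psi_j^2}}\ll_{j_0,\varepsilon}U^{k^*}\ll_{j_0,\varepsilon}\prod_{L\in\cL^*}\frac{\beta^+(L(y))}{\mean{\beta^+}}.
\]
The two measures have the same remaining weights, and their normalizations are given by \eqref{e1}. So $\mu_N\ll_{j_0,\varepsilon}\nu$ pointwise on $\mathcal G$, uniformly in $i$ and in the family. Thus
\[
\mu_N(\mathcal E)\le O_{j_0}(\varepsilon)+O_{j_0,\varepsilon}(\varepsilon_i/\delta^2).
\]
Choosing $\varepsilon$ small and then $i$ large proves (4). \qed

\section{Infinite Sumsets along Shifted Primes}
\subsection{A correspondence principle}
Fix $a,v,\sigma$ as in Theorem \ref{clique}. Put $k_n=K_0+\dots+K_n$. Choose the $K_n$ to satisfy the growth condition of Proposition \ref{main}, together with $K_1\ge a$ and $K_n\ge n3^{k_{n-1}}$. Let $W_n$ be the product of the primes $\le k_n+1$. For $b\in\N$ put $L_b(y)=y+vb+\sigma$. The \emph{type} of an integer is $1$ if it is prime, $2$ if it is a product of two primes, and $3$ otherwise.

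We construct sets $\cB_n\subset\N$ of size $K_n$, and put $\cL_n=\{L_b:b\in\cB_n\}$. We also construct compatible classes $c_n\bmod W_n$, with $\cB_n$ contained in the class $c_n$. They have the following property:
\begin{quote}
$(1+v)y+\sigma$ and all forms in $\cL_0,\dots,\cL_{n-1}$ are coprime to $W_n$ at $y=c_n$.
\end{quote}
Take $c_1=0$. For $n\ge2$ the property holds at the primes dividing $W_{n-1}$, by induction and because $L_b(c_{n-1})\equiv(1+v)c_{n-1}+\sigma$ for $b\in\cB_{n-1}$. Every other prime exceeds $k_{n-1}+1$, and at most $k_{n-1}+1$ classes are excluded modulo such a prime. So $c_n$ exists.

At stage $n$, apply Proposition \ref{main} to $\cL_0,\dots,\cL_{n-1}$ and $c_n\bmod W_n$. Take $N\ge3$ larger than all earlier elements. Take it so large that the conclusions hold for $\delta=1,\frac12,\dots,\frac1n$ and that all point masses are at most $1/K_n$. Call the resulting measure $\mu^{(n)}$.

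The types of the $k_{n-1}$ values $L(y)$ divide the integers into at most $3^{k_{n-1}}$ cells. A cell of measure $t$ contains at least $K_nt$ points of the support of $\mu^{(n)}$. So we can choose $K_n$ points of the support such that each cell receives $K_nt$ of them, rounded up or down. These points form $\cB_n$. They are at least $3$, so no two of our forms are proportional.

Let $\cL=\bigcup_n\cL_n$, and let $\Omega$ be the compact space $\{1,2,3\}^{\cL}$. Each integer $y$ determines the point $\pi(y)\in\Omega$ that records the types of the values $L(y)$. For a clopen set $S\subset\Omega$ we write $y\in S$ when $\pi(y)\in S$. Along a subsequence, $\pi_*\mu^{(n)}$ converges weakly to a probability measure $\mu$. All limits below are taken along this subsequence or a further one. By the choice of $\cB_n$, every clopen $S$ satisfies
\begin{equation}\label{sample}
|\cB_n\cap S|/K_n\longrightarrow\mu(S).
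\end{equation}
For $b\in\bigcup_n\cB_n$, let $A_1(b)$ and $A_2(b)$ be the clopen sets on which $L_b$ has type $1$ and type at most $2$, respectively.

\begin{lem}\label{select}
There is a Borel function $\Gamma\colon\Omega^2\to[0,4]$ with $\iint\Gamma\,d\mu\,d\mu=1$, which under GEH is at most $2$, such that the following holds. Let $S\subset\Omega$ be clopen and let $Z\subset\Omega$ be Borel.
\begin{enumerate}
\item If $\iint_{S\times Z}\Gamma\,d\mu\,d\mu>0$, there are arbitrarily large $b\in S\cap\bigcup_n\cB_n$ with $\mu(Z\cap A_1(b))>0$.
\item If $\mu(S)>0$ and $\mu(Z)>0$, there are arbitrarily large $b\in S\cap\bigcup_n\cB_n$ with $\mu(Z\cap A_2(b))>0$.
\end{enumerate}
\end{lem}

\begin{proof}
The four conclusions of Proposition \ref{main} concern locally constant functions on $\Omega$, so they hold for $\mu$. Apply them to $F=\{L_b:b\in\cB_i\cap S\}$, for which $d_F\to\mu(S)$ by \eqref{sample}. If $\mu(S)>0$, conclusion (2) gives
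\[
\mu\Bigl(\bigcup_{b\in\cB_i\cap S}A_2(b)\Bigr)\longrightarrow1.
\]
This proves the second assertion.

Put $Y_i^S=(u_iK_i)^{-1}\sum_{b\in\cB_i\cap S}\one_{A_1(b)}$. By conclusion (3), these functions are bounded in $L^2(\mu)$ for large $i$. There are countably many clopen sets, so after passing to a subsequence the limit
\[
\Lambda(S,T)=\lim_i\int_TY_i^S\,d\mu
\]
exists for all clopen $S,T$. It is additive in each argument. Conclusion (1) gives $\Lambda(\Omega,\Omega)=1$, and conclusion (3) gives $0\le\Lambda(S,T)\le4\mu(S)\mu(T)$. Under GEH, conclusion (4) and the $L^2$ bound improve $4$ to $2$.

So $\Lambda$ extends to a positive bounded functional on $L^1(\mu\times\mu)$, which is represented by a function $\Gamma$ with the stated bounds. Approximating $Z$ by clopen sets and using the $L^2$ bound again, we get $\int_ZY_i^S\,d\mu\to\iint_{S\times Z}\Gamma$. The first assertion follows.
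\end{proof}

\subsection{Proof of Theorem \ref{clique}}
Let $S_0$ be the clopen set on which $ay+\sigma$ has type $1$. Then $\mu(S_0)\ge u_0/3>0$. Suppose that $S_{j-1}$ is clopen and has positive measure. By Lemma \ref{select}(2) with $S=Z=S_{j-1}$, there is $b_j\in S_{j-1}$, larger than the earlier terms, such that
\[
S_j=S_{j-1}\cap A_2(b_j)
\]
has positive measure. Every $b_j$ lies in $S_0$, and in $A_2(b_i)$ for all $i<j$. This is the assertion of the theorem. \qed

\subsection{Proofs of Theorems \ref{mixed} and \ref{geh}}
Take $a=v=\sigma=1$. Let $\mathcal D=\{\Gamma>0\}$, and let $\mathcal D^t$ be its transpose. Both have positive measure for $\mu\times\mu$.

\begin{lem}\label{twosided}
Let $\mathcal C\subset\mathcal D$ be a Borel set of positive measure. There are integers $b_1<c_1<b_2<c_2<\cdots$ with $b_i+c_j+1\in\PP$ for $i\le j$ and $b_i+c_j+1\in\PP_2$ for $i>j$. If also $\mathcal C\subset\mathcal D^t$, then all these sums can be made prime.
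\end{lem}

\begin{proof}
We maintain clopen sets $S,T$ such that $\mathcal C\cap(S\times T)$ has positive measure, starting from $S=T=\Omega$.

To choose the next $b$, let $Z$ be the set of $\xi'\in T$ for which $\{\xi\in S:(\xi,\xi')\in\mathcal C\}$ has positive measure. Then $\iint_{S\times Z}\Gamma>0$. Lemma \ref{select}(1) gives an arbitrarily large $b\in S$ with $\mu(Z\cap A_1(b))>0$. Replace $T$ by $T\cap A_1(b)$. By Fubini's theorem the required positivity is preserved.

To choose the next $c$, let $Z'$ be the set of $\xi\in S$ for which $\{\xi'\in T:(\xi,\xi')\in\mathcal C\}$ has positive measure. Both $Z'$ and $T$ have positive measure. Lemma \ref{select}(2) gives an arbitrarily large $c\in T$ with $\mu(Z'\cap A_2(c))>0$. Replace $S$ by $S\cap A_2(c)$; positivity is again preserved. If $\mathcal C\subset\mathcal D^t$, then $\iint_{T\times Z'}\Gamma>0$, and we may use Lemma \ref{select}(1) and $A_1(c)$ instead.

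Alternating these two steps produces the required sequences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
Apply Lemma \ref{twosided} with $\mathcal C=\mathcal D$, and replace $c_j$ by $c_j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geh}]
Since $\Gamma\le2$ and $\Gamma$ has integral $1$, both $\mathcal D$ and $\mathcal D^t$ have measure at least $1/2$.

\textbf{Case that $\mathcal D\cap\mathcal D^t$ has positive measure.} Apply Lemma \ref{twosided} with $\mathcal C=\mathcal D\cap\mathcal D^t$, and take $B=\{b_i\}$ and $C=\{c_j+1\}$.

\textbf{Case that $\mathcal D\cap\mathcal D^t$ is null.} Then $\mathcal D\cup\mathcal D^t$ has full measure. By symmetry, $\mathcal D$ occupies half of $S\times S$ for every clopen $S$. So $\iint_{S\times S}\Gamma>0$ whenever $\mu(S)>0$. We can therefore repeat the proof of Theorem \ref{clique}, starting from $S_0=\Omega$ and using Lemma \ref{select}(1). This gives $b_1<b_2<\cdots$ with $b_i+b_j+1$ prime for all $i\ne j$. Take $B=\{b_{2j}\}$ and $C=\{b_{2j-1}+1\}$.
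\end{proof}

\begin{rem}
The exact constant $2$ matters. On $\Z/(2n+1)\Z$, the normalized indicator of $\xi'-\xi\in\{1,\dots,n\}$ is bounded by $2+1/n$, and neither case of the argument works for it. This is why the level used by the first bins had to be recovered in the proof of Proposition \ref{main}(4).
\end{rem}

\section{Other Applications}
\subsection{Recurrence along an infinite difference set}
Theorem \ref{clique} with $v=-1$ shows that $\PP_2-1$ contains all positive differences of an infinite set of primes. This gives an infinite form of S\'ark\"ozy's theorem for shifted almost primes.

\begin{cor}
Let $(X,\mathcal X,\rho,T)$ be a measure preserving system, and let $\rho(A)>0$. There are primes $p_1<p_2<\cdots$ such that $p_j-p_i\in\PP_2-1$ for all $i<j$, and
\[
\rho(T^{-p_1}A\cap\dots\cap T^{-p_k}A)>0\qquad\text{for every }k.
\]
\end{cor}

\begin{proof}
Take $a=\sigma=1$ and $v=-1$ in Theorem \ref{clique}, and put $p_j=b_j+1$. By Bergelson's intersectivity lemma \cite{Be}, sets of a fixed positive measure have an infinite subsequence all of whose finite intersections have positive measure. Apply this to the sets $T^{-p_j}A$.
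\end{proof}

By the Furstenberg Correspondence Principle, for every set $E\subset\N$ of positive upper Banach density there is such a sequence of primes for which $E$ contains a translate of every initial segment.

\subsection{An almost prime in every bin}
A finite set of integers is \emph{admissible} if it misses a residue class modulo every prime. For primes, the method of \cite{BFM} reaches only some of the bins of such a set. For $\PP_2$ we reach all of them.

\begin{thm}
For every $n$ there is $K$ with the following property. If an admissible set is partitioned into parts $H_1,\dots,H_n$ of size at least $K$, then there are infinitely many $y$ such that every $y+H_j$ meets $\PP_2$.
\end{thm}

\begin{proof}
Take $a=\sigma=1$, $\delta=1/(2n)$ and $i_0=\max(1,i(\delta))$ in Proposition \ref{main}, and let $K=K_0+\dots+K_{i_0+n}$. After a translation we may assume $1\in H_1$. Form the bins $\cL_0,\dots,\cL_{i_0}$ from $H_1$, and the bin $\cL_{i_0+j}$ from unused elements of $H_j$ for $1\le j\le n$. Admissibility provides a suitable class $c\bmod W$. By conclusion (2), for all large $N$, each of the last $n$ bins contains an element of $\PP_2$ outside an event of probability at most $1/(2n)$. So with probability at least $1/2$ they all do.
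\end{proof}

\end{document}
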